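# Critical window and tricritical point of the log-normal Rosenzweig–Porter model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the log-normal Rosenzweig–Porter (LN-RP) model the fractal dimension of eigenfunctions is predicted to jump at the Anderson transition, and the nature of the states at the tricritical point has remained unsettled. We prove a criterion that expresses the volume of the eigenfunction support through the largest eigenvalue of an explicit integral operator. For tail parameter $0<p<1$ it gives the mobility edge and resolves the jump into a continuous function of disorder and energy. For $p=1$ it gives the exact threshold. It also shows that the tricritical states occupy $N\exp[-(c+o(1))(\ln N)^{1/4}]$ sites, with an explicit constant $c$. They are therefore extended but not ergodic.

## I. Introduction

Eigenstates of disordered interacting systems can spread over a diverging number of configurations while filling a vanishing fraction of the Hilbert space. The Gaussian Rosenzweig–Porter (RP) model is the simplest ensemble with such states [1].

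Khaymovich, Kravtsov, Altshuler and Ioffe [2] gave its hopping $U$ a log-normal distribution, with typical value $N^{-\gamma/2}$ and tail parameter $p$. They used the criterion that states are localized if $S_1=N\langle|U|\rangle\to0$. For $p\le1$ this puts the Anderson transition at
$$\gamma_{AT}=4/(2-p).$$
They argued that the fractal dimension $D_1$ jumps on this line, and that the fractal phase ends at a tricritical point $(p,\gamma)=(1,4)$ associated with random regular graphs.

The exponents inside the phases of this model and of its Lévy analogue were later studied by cavity arguments [3,4]. Less is known about the transition itself. Khaymovich and Kravtsov [5] predicted a finite-size crossover region of width $\ln\ln N/\ln N$ at $p=1$. Kutlin and Vanoni [6] reported indications that the tricritical point is delocalized. These treatments are heuristic. Rigorous results for RP matrices [7,8] assume Gaussian hopping or bounded normalized moments, which excludes LN-RP.

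In this paper we determine the support of the eigenfunctions across the transition for all $0<p\le1$. We prove a general criterion (Sec. III) with three consequences (Sec. IV).

1. The condition $S_1\to0$ does not imply localization. The threshold is $S_1=g_c/\ln N$ for $p<1$ and $S_1=g_c/\sqrt{\ln N}$ for $p=1$, and we compute $g_c(E)$.
2. For $p<1$ the dimension $D_1$ rises continuously from zero above the threshold, Eqs. (5) and (6).
3. The tricritical states have $D_1=1$ but occupy a vanishing fraction of the sites, Eq. (10).

Several ingredients are known. The cavity recursion, its tail exponent $1/2$ and the logarithm in the threshold go back to Ref. [9]. The corresponding threshold is proved for trees and regular graphs of large fixed degree [10]. Linearizing on a finite range of logarithmic level widths is familiar from the heuristic theory of the correlation volume and of fronts with a cutoff [11]. We also use spectral averaging [12], fractional moments [13] and descent in the spectral scale [14].

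What we add is the kernel (2) and matching bounds for the finite dense matrix. No tree approximation is made.

## II. The model

Let $H$ be a real symmetric $N\times N$ matrix with independent entries on and above the diagonal. The diagonal entries have a fixed density $\rho(\varepsilon)\le C/(1+\varepsilon^2)$, for example a Gaussian or a box. The off-diagonal entries are copies of a variable $U$ whose law is even and depends on $N$.

Put $L=\ln N$. In the LN-RP model, $\ln(1/|U|)$ is Gaussian with mean $\gamma L/2$ and variance $p\gamma L/2$, so that
$$\langle|U|^q\rangle=N^{-\frac{\gamma q}{2}(1-\frac{pq}{2})},\qquad S_1=N^{1-\gamma/\gamma_{AT}}.\tag{1}$$

To measure the support, draw $H$, choose an eigenstate $(E_\alpha,\psi_\alpha)$ uniformly, and choose a site $i$ with probability $\psi_\alpha(i)^2$. We call
$$V=\psi_\alpha(i)^{-2}$$
the *support volume*.

Suppose that $V_1\le V\le V_2$ with probability $1-o(1)$. Then almost every state has almost all its weight on at most $V_2$ sites, and vanishing weight on any set of $o(V_1)$ sites. Sites with $\psi_\alpha(i)^2<N^{-2}$ contribute $o(1)$ to the entropy. Hence the limit of $\ln V/L$ is also the limit of $D_1=-L^{-1}\sum_i\psi_\alpha(i)^2\ln\psi_\alpha(i)^2$ for almost every state. Here "almost every" means all but a vanishing fraction.

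Below, $C$ and $c$ are positive constants independent of $N$, and $\langle X;B\rangle$ is the average of $X$ times the indicator of $B$.

## III. Criterion for the support volume

Choose a logarithmic scale $\ell$, with either $\ell=L$ or $\ln L\le\ell=o(L)$. Set $A_*=1$ in the first case and $A_*=\infty$ in the second. Write $|U|=e^{-\ell u}$ and resolve $S_1$ in $u$:
$$\mu_N(du)=\ell N\,\langle|U|;\ u\in du\rangle .$$
We impose three conditions.

- **(C1)** $\mu_N\to\mu$ vaguely, and every unit interval has $\mu_N$-mass at most $C$.
- **(C2)** $\sigma\equiv N\langle\min(1,|U|^{3/2})\rangle\le C\ell^{-2}$.
- **(C3)** The function $\omega(y)=\langle\min(1,U^2y)\rangle$ obeys $\omega(sy)\ge c\,s^c\,\omega(y)$ for $s\ge1$ and $sy\le N^2$.

By (C2), the hoppings with $|U|>1$ form a matrix of mean rank $o(N)$, and the other hoppings have mean squared Hilbert–Schmidt norm $o(N)$. The density of states therefore tends to $\rho$.

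Define
$$K(a,a')=\mu\Big(\frac{|a-a'|}{2}<u<\frac{a+a'}{2}\Big),\tag{2}$$
and let $\lambda(A)$ be the largest eigenvalue of this kernel on $L^2(0,A)$. The function $\lambda$ is continuous, and strictly increasing where it is positive (Appendix B). Define $A(E)$ by
$$\rho(E)\,\lambda\big(A(E)\big)=1,\tag{3}$$
with $A(E)=\infty$ if there is no solution.

**Criterion.** *Assume (C1)–(C3). Let $\rho$ be continuous and positive near a compact interval $I$, and condition on $E_\alpha\in I$. The following hold in probability as $N\to\infty$.*

*(a) If $\min(A(E),A_*)$ is finite on $I$, then*
$$\ell^{-1}\ln(N/V)-\min\big(A(E_\alpha),A_*\big)\to0.\tag{4}$$

*(b) If $\ell=L$, $\sigma\le L^{-3}$ and $\rho\lambda(1)<1$ on $I$, then $V=O(1)$.*

*(c) If $\ell=\sqrt L$, $\mu_N(\mathbb R)\le C$ and $4\rho\limsup_N\int_0^\infty u\,d\mu_N<1$ on $I$, then $V=O(L)$.*

Physically, $\rho K$ transfers a level width $e^{-\ell a}$ at one site to a width $e^{-\ell a'}$ at the next. Widths below the typical one, $e^{-\ell A}$, are lost in the background. Equation (3) says that the typical width makes this transfer marginal. The proof occupies Secs. V–VII.

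## IV. Phase diagram in the critical window

For LN-RP, completing the square shows that $\mu_N$ is a Gaussian measure with mass $\ell S_1$, mean $(1-p)\gamma L/(2\ell)$ and variance $p\gamma L/(2\ell^2)$. This gives (C1) in each case below. The other conditions are checked in Appendix C.

### A. The line $0<p<1$

Take $\ell=L$ and $S_1=g/L$ with $g$ fixed. Then $\mu$ is a point mass $g$ at
$$\kappa=\frac{2(1-p)}{2-p}.$$
Thus $\lambda(A)=g\kappa\Lambda(A/\kappa)$, where $\Lambda(y)$ is the largest eigenvalue of the parameter-free kernel $\mathbf 1(|a-a'|<2<a+a')$ on $(0,y)$.

The mobility edge is
$$g_c(E)=\frac{1}{\rho(E)\,\kappa\,\Lambda(1/\kappa)}.$$
For $g<g_c$ the states occupy $O(1)$ sites. For $g\ge g_c$,
$$D_1=1-\kappa\,\Lambda^{-1}\Big(\frac{1}{\kappa g\rho(E)}\Big).\tag{5}$$

For $1<y\le2$ the kernel lives on $(2-y,y)$. There it has the positive eigenfunction $\sin\frac{\pi(a+y-2)}{4(y-1)}$, with eigenvalue $\Lambda(y)=4(y-1)/\pi$. This range covers the whole window when $p\le2/3$, and then
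$$\boxed{D_1=\max\Big(0,\ \frac{p}{2-p}-\frac{\pi}{4g\rho(E)}\Big)},\qquad g_c=\frac{\pi(2-p)}{4p\,\rho(E)}.\tag{6}$$

For every $p<1$ we have $D_1\to p/(2-p)$ as $g\to\infty$. For $p\le1/2$ this is half the jump proposed in Ref. [2]. The limiting height is accessible to power counting of the kind used in Ref. [3]. The threshold and the profile (5) are not.

In terms of $\gamma$ the window is
$$\gamma=\gamma_{AT}\Big[1+\frac{\ln L-\ln g}{L}\Big].\tag{7}$$
So $D_1$ is a function of $L(\gamma-\gamma_c)$, where $\gamma_c$ is (7) at $g=g_c$. This is finite-size scaling with exponent $\nu=1$ about a drifting critical point.

### B. The transition at $p=1$

Take $\ell=\sqrt L$ and $S_1=g/\sqrt L$, that is, $\gamma=4+(2\ln L-4\ln g)/L$. Then $\mu(du)=g\,e^{-u^2/4}du/\sqrt{4\pi}$ and
$$K(a,a')=\frac g2\Big[\operatorname{erf}\frac{a+a'}{4}-\operatorname{erf}\frac{|a-a'|}{4}\Big].$$
Appendix B gives $\lambda(\infty)=4g/\sqrt\pi$, so
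$$g_c(E)=\frac{\sqrt\pi}{4\rho(E)}.\tag{8}$$

For $g<g_c$, part (c) gives $V=O(\ln N)$ and $D_1=0$. For $g>g_c$, part (a) gives
$$V=Ne^{-(A+o(1))\sqrt{\ln N}},\qquad A\simeq\pi\sqrt{8/3}\,(1-g_c/g)^{-1/2}\quad\text{as }g\downarrow g_c.\tag{9}$$
Here $D_1$ jumps from $0$ to $1$ even inside the window.

### C. The tricritical point

At $p=1$, $\gamma=4$ we have $S_1=1$. For $\ell=(4\pi L)^{1/4}$ the density of $\mu_N$ is $e^{-\ell^2u^2/4L}\to1$, so $K(a,a')=\min(a,a')$. The positive eigenfunction is $\sin(\pi a/2A)$, and $\lambda(A)=4A^2/\pi^2$. Therefore
$$\boxed{V=N\exp\Big[-(1+o(1))\,\frac{\pi\,(4\pi\ln N)^{1/4}}{2\sqrt{\rho(E)}}\Big]}.\tag{10}$$
The tricritical states are delocalized, as suggested in Ref. [6]. They are not weakly ergodic in the sense of Ref. [2], because $V/N\to0$.

## V. Adding one site

We use matrices of sizes $N+O(L^2)$, all with the same entry distributions. For $z=E+i\eta$ let $G=(H-z)^{-1}$ and $w_j=\operatorname{Im}G_{jj}=\eta\|Ge_j\|^2$.

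Attach a new site $0$ with energy $\varepsilon_0$ and an independent row $\mathbf U$. Tildes refer to the enlarged matrix, and a subscript $U$ denotes averaging over $\mathbf U$ alone. Put
$$\Sigma=\mathbf U^TG\mathbf U,\qquad Q=\operatorname{Im}\Sigma=\eta\|G\mathbf U\|^2,\qquad\Gamma=\eta+Q.$$
Then $\tilde G_{00}=1/(x-i\Gamma)$, where $x=\varepsilon_0-E-\operatorname{Re}\Sigma$. We write $r=|x-i\Gamma|$.

Integration over $\varepsilon_0$ gives the Wegner bound $\langle w_j\rangle\le\pi\sup\rho$. Removing site $j$ gives
$$G-G^{(j)}=Ge_je_j^TG/G_{jj}.\tag{11}$$

**Reduction to a fixed energy.** The spectrum is almost surely simple. The eigenvalues seen from site $0$ solve $\varepsilon_0=E+\Sigma(E)$, and their weight on that site is $1/(1+\Sigma'(E))$. Changing variables from $\varepsilon_0$ to $E$ on each branch gives, for any $f\ge0$,
$$\langle f(E_\alpha,V)\rangle=\int dE\,\big\langle\rho(E+\Sigma(E))\,f(E,1+\Sigma'(E))\big\rangle .\tag{12}$$
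Since $\rho$ is bounded, it suffices to estimate $1+\Sigma'(E)=1+\|G(E)\mathbf U\|^2$ for a matrix of size $N-1$ and a uniformly random $E$.

By compactness we may work on a short interval $J$. Fix $\rho_\pm$ and a small $\delta>0$ such that $\rho_-\le\rho\le\rho_+-\delta$ within distance $3\delta$ of $J$.

For a scale $\eta_0\to0$ specified below, take $E_0$ uniform in $J$ and put $z_0=E_0+i\eta_0$. Let $E=E_0+\eta_0\zeta$ with $\zeta$ uniform in $[-1,1]$. The law of $E$ tends to the uniform one in total variation. For $\eta\le\eta_0$,
$$\langle w_j(E+i\eta)\rangle_\zeta\le\pi w_j(E_0+i\eta+i\eta_0)\le2\pi w_j(z_0),\tag{13}$$
and likewise for $Q$. The first inequality bounds the box by a Poisson kernel. The second uses that $w_j/\eta$ decreases in $\eta$.

**Estimates for the new row.** Let $\hat U=U\mathbf 1(|U|\le1)$ and $\tau=\ell^{-3/2}$. Define
$$\theta(H,z)=\sum_k\langle\min(1,\hat U^2|G_{kk}|)\rangle_U+\langle\hat U^2\rangle\|G\|_{HS},\qquad M(T)=\sum_k\omega(w_k/T).$$
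Appendix A proves the following for $N\eta\ge1$.

**(i)** Adding or removing a site changes $\theta$ by at most $2\sigma/(N\eta)$.

**(ii)** With probability $1-o(1)$, $\theta\le\tau$ for all $\eta\ge1/N$, both at $E$ and at $E_0$.

**(iii)** If $\theta\le4\tau$, then $P_U(|\Sigma|>\delta/2)\le C\tau$. Moreover, with $Y_j=U_j^2G_{jj}$,
$$P_U\Big(|\Sigma-Y_j|>\tfrac\delta4(1+|Y_j|^{1/2})\ \Big|\ U_j\Big)\le C\tau .$$

**(iv)** With absolute constants,
$$c\min(1,M(T))\le\langle\min(1,Q/T)\rangle_U\le M(T),\qquad P_U(Q<cT)\le CM(T)^{-1/2}.$$

**Origin of the kernel.** Write $\Gamma=e^{-\ell a}$ and $r=e^{-\ell v}$. Through a hopping $U$, site $0$ contributes the width
$$T=U^2\Gamma/r^2=e^{-\ell(a+2u-2v)}$$
to a further site. Note that $\sqrt T=\sqrt\Gamma\,|U|/r$. Counting both signs of $x$,
$$\frac{dx}{r}=\frac{2\ell\,dv}{\sqrt{1-e^{-2\ell(a-v)}}},\qquad v<a.\tag{14}$$
This is $2\ell\,dv$ plus a positive measure of total mass $2\ln2$.

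Keep the part $2\ell\,dv$ and the range $U^2\le r\le1$. Then $N\int dx\,\langle\sqrt T f(a+2u-2v)\rangle$ becomes $\sqrt\Gamma\,K_Nf(a)$, where
$$K_Nf(a)=\int_{u>0}\!\mu_N(du)\int_0^{\min(a,2u)}\!\!2f(a+2u-2v)\,dv=\int_{u>0}\!\mu_N(du)\int_{|a-2u|}^{a+2u}\!f.\tag{15}$$

Let $f$ be bounded with compact support. For bounded $a$, the last inner integral is uniformly Lipschitz in $(a,u)$, and it vanishes at $u=0$ and for large $u$. Hence $K_Nf\to Kf$ locally uniformly, and $Kf$ is continuous.

## VI. Stability of narrow levels

We first prove that $V=O(N\eta_0)$ in each of three cases:

- (a) $\eta_0=e^{-\ell A_-}$, where $0<A_-<A_*$ and $\rho_+\lambda(A_-)<1$;
- (b) $\eta_0=1/N$;
- (c) $\eta_0=L/N$.

In (b) and (c), choose $\rho_+$ so that it still satisfies the strict inequality in the criterion, and put $A_-=\ell^{-1}\ln(1/\eta_0)$. Until the last paragraph of this section, $z=z_0$.

### A. Test functions

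In (a) and (b), Appendix B provides a smooth positive $\phi$ on $[0,A_-]$ with $\rho_+K\phi\le(1-c)\phi$, where $K$ acts on that interval. Extend $\phi$ by its endpoint values. In (c) take $\phi=1$. Define
$$F(T)=\min\big(T/\sqrt{\eta_0},\sqrt T,1\big)\,\phi\big(\ell^{-1}\ln(1/T)\big).$$
On $(\eta_0,1)$ we have $TF'/F=\frac12+O(1/\ell)$ and $T^2F''/F=-\frac14+O(1/\ell)$. The slope drops at both ends of this range. So $F$ is nondecreasing, concave and subadditive.

Equivalently, $F(T)=\sqrt Tf(a)$ for $T=e^{-\ell a}$, with $f(a)=\phi(a)e^{-\ell\operatorname{dist}(a,[0,A_-])/2}$. For large $N$,
$$\rho_+K_Nf\le(1-c)\phi\quad\text{on }[0,A_-].\tag{16}$$
In (a) and (b) this holds because the exponential tails of $f$ contribute $O(1/\ell)$. In (c) it follows from $K_Nf\le4\int_0^\infty u\,d\mu_N$.

To control the level shift, introduce
$$h(\Sigma)=\delta(1+|\Sigma|)^{-1/2}+\sup\{\rho(\varepsilon):|\varepsilon-E_0-\Sigma|\le\delta\},$$
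where an empty supremum is zero. Then $h\le\rho_+$ for $|\Sigma|\le\delta$, and $h\le C(1+|\Sigma|)^{-1/2}$ everywhere.

### B. Averaging over the hopping

Let $S=\sum_jU_j^2w_j$, which is the average of $Q$ over the signs of the $U_j$. Concavity and subadditivity give
$$F(Q)\le R\,F(S)\le R\sum_jF(U_j^2w_j),\qquad R=1-\vartheta+\vartheta Q/S,$$
with $\vartheta=SF'(S)/F(S)\in[0,1]$. The sign average of $R$ is $1$. That of $R^4$ is bounded, by Khintchine's inequality.

Suppose $\theta\le4\tau$. Applying (iii), with Hölder's inequality on its exceptional event, we find that the average of $Rh(\Sigma)$ at fixed $|U_j|$ is at most $b(|Y_j|)$, where
$$b(y)=\rho_+\mathbf 1(y\le1)+C\,\mathbf 1(y>\delta/4)(1+y)^{-1/2}+C\tau^{3/4}.$$
Therefore
$$\langle h(\Sigma)F(Q)\rangle_U\le\frac1N\sum_j\Xi(G_{jj}),\qquad\Xi(G_{jj})=N\big\langle F(U^2w_j)\,b(|U^2G_{jj}|)\big\rangle_U.\tag{17}$$

### C. Averaging over the site energy

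We claim that
$$\langle\Xi(\tilde G_{00})\rangle_{\varepsilon_0}\le(1-c)\,h(\Sigma)F(\Gamma).\tag{18}$$

Consider first $r\le\delta$. There $0\le a\le A_-$, and the density of $x$ is at most $h(\Sigma)$. The first term of $b$, with the part $2\ell\,dv$ of (14), contributes at most $h\sqrt\Gamma\,\rho_+K_Nf(a)$.

All remaining terms have $dx/r$-integral at most $C(1+\ell A_-\tau^{3/4})$. This is multiplied by
$$h\sqrt\Gamma\;\ell^{-1}\!\int\mu_N(du)\sup_{0\le v\le a}f(a+2u-2v)\le Ch\sqrt\Gamma/\ell .$$
The inequality uses (C1), or the bounded total mass in case (c). Since $A_-\le\ell$ and $\tau^{3/4}=\ell^{-9/8}$, these terms are $o(1)\,hF(\Gamma)$.

For $r>\delta$, the same mass bounds give $\Xi\le C\sqrt{\tilde w_0}/\ell$. Also
$$\sqrt{\tilde w_0}=\sqrt\Gamma/r\le C\min(1,\sqrt\Gamma)(1+r)^{-1/2}.$$
Since $1+|\Sigma|\le(1+r)(1+|\varepsilon_0-z_0|)$, we obtain
$$\langle\sqrt{\tilde w_0};\,r>\delta\rangle_{\varepsilon_0}\le Ch(\Sigma)F(\Gamma).\tag{19}$$
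This region also contributes $o(1)\,hF(\Gamma)$. Now (18) follows from (16).

### D. Iteration

For a matrix of size $n-k$, let $\chi_k$ be the indicator of $\theta\le3\tau+2(k+1)\sigma/(N\eta_0)$. In all three cases this threshold stays below $4\tau$ for $k\le C\ln(1/\eta_0)$.

Put $y_k=\langle\chi_kh(\Sigma)F(Q)\rangle\le C$. By (i), $\chi_k(H)\le\chi_{k+1}(H^{(j)})$, and the latter does not depend on $\varepsilon_j$. Combining (17), (18) and $F(\Gamma)\le F(Q)+F(\eta_0)$ gives
$$y_k\le(1-c)\,y_{k+1}+C\sqrt{\eta_0}.$$
After $C\ln(1/\eta_0)$ steps we find $y_0\le C\sqrt{\eta_0}$. With (ii), (iii) and Markov's inequality, this gives $Q(z_0)=O(\eta_0)$ in probability.

Equations (14) and (19) also give $\langle\sqrt{\tilde w_0}\rangle_{\varepsilon_0}\le C\ln(1/\eta_0)\,hF(\Gamma)$. In case (a) we thus have, for later use,
$$\big\langle\sqrt{w_j(z_0)};\ \theta(H,z_0)\le3\tau\big\rangle\le C\ell\sqrt{\eta_0}.\tag{20}$$

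Finally take $\eta=s/N$ with $s$ small and fixed. By the Wegner bound, with probability at least $1-Cs$ no eigenvalue lies within $\eta$ of $E$. On that event $\Sigma'(E)\le2Q(E+i\eta)/\eta$. By (13), this is $O(N\eta_0)$ in probability. Equation (12) yields $V=O(N\eta_0)$, which proves (b), (c) and one half of (a).

## VII. Instability against hybridization

It remains to bound $V$ from below where $A(E)<A_*$. Take $A_-<A_+$ with
$$\rho_+\lambda(A_-)<1<\rho_-\lambda(A_+),\qquad2A_+-A_-<A_*.$$
Keep $\eta_0=e^{-\ell A_-}$ and put $t=e^{-\ell A_+}$. We lower $\eta$ through the values $t,t/2,t/4,\dots$, stopping at a value $\eta_1$ within a factor $2$ of $\eta_0/(Nt)$. Note that $\eta_1\ll t$ and $N\eta_1\ge e^{c\ell}$.

We follow the quantity
$$\mathcal N(H)=\langle\min(1,\Gamma/t)\rangle_U .$$
It equals $1$ at $\eta=t$ and falls by at most a factor $2$ per step. We show that it is unlikely ever to enter the interval $(\delta/2,\delta]$. In subsections A and B, $\eta$ is one of these values and $\theta(H,z)\le2\tau$.

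### A. Growth of the tail

Appendix B provides a function $0\le\varphi\le1$, supported in $[0,A_+]$, and a constant $c_0>0$ independent of $\delta$, such that
$$\rho_-K\varphi\ge(1+c_0)\varphi+c_0\ \text{ where }\varphi>0,\qquad K\varphi(A_+)>0.\tag{21}$$
With $T_j=U_j^2w_j=e^{-\ell a_j}$, define
$$\Psi(G_{jj})=N\big\langle\sqrt{T_j}\,\varphi(a_j);\ T_j\ge\ell t,\ |Y_j|\le\delta/4\big\rangle_U ,$$
$$\Phi(\Sigma)=\langle\Psi(\tilde G_{00})\rangle_{\varepsilon_0},\qquad X(H)=\langle\Phi(\Sigma)\rangle_U.$$
By (C1), $\Psi(G_{jj})\le C\sqrt{w_j}$. Integration over $\varepsilon_0$ then gives $X\le C$.

Let $|\Sigma|\le\delta$ and $\Gamma=e^{-\ell a}$ with $a\le A_++1$. Restrict the integral in $\Phi$ to $r\le\delta$, where the density of $x$ is at least $\rho_-$. Compared with (15), all the restrictions together remove a set of $v$ of measure $O(\ln\ell/\ell)$. Hence
$$\Phi(\Sigma)\ge\sqrt\Gamma\,\big[\rho_-K\varphi(a)-o(1)\big].\tag{22}$$

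Suppose that $\mathcal N(H)\le2\delta$. By (iv), $M(t)\le C_0\delta$ with an absolute constant $C_0$. Condition on a value of $U_j$ that contributes to $\Psi$. By (iii) and (iv), with probability at least $1-2C_0\delta-o(1)$ we have
$$T_k<t\ \text{ for all }k\ne j,\qquad\eta\|G(\mathbf U-U_je_j)\|^2\le t,\qquad|\Sigma|\le\delta.$$
Together with $T_j\ge\ell t$, these events are disjoint for different $j$. On each of them the triangle inequality gives $\Gamma=T_j(1+o(1))$.

Summing (22) over these events and using (21), we obtain, for small $\delta$ and some fixed $q>1$,
$$X(H)\ge\frac qN\sum_j\Psi(G_{jj})\qquad\text{if }\mathcal N(H)\le2\delta.\tag{23}$$

If in addition $\mathcal N(H)>\delta/2$, then $P_U(\Gamma\ge\delta t/4)\ge\delta/4$. By (C3), $P_U(Q>\ell t)\le M(\ell t)=o(1)$. So with probability at least $\delta/8$ we have both $a=A_++o(1)$ and $|\Sigma|\le\delta$. Equations (21) and (22) give
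$$X(H)\ge c\sqrt t\qquad\text{if }\delta/2<\mathcal N(H)\le\delta.\tag{24}$$

### B. Influence of one site on the typical width

To iterate (23), we must show that adding site $j$ hardly increases $\mathcal N$. This has to hold even for the rare sites that dominate $\Psi$.

Put $\xi=(G\mathbf U)_j$ and $y=|\xi|^2/w_j$. By (11), removing $j$ changes $\Gamma$ by at most $y$. It therefore lowers $\min(1,\Gamma/t)$ by at most $\min(1,y/\Gamma)$.

For the truncated row $\hat{\mathbf U}$ the mean of $y$ is at most $\sigma/(N\eta)$, so $P_U(y>\delta/2)\le C\sigma$. With (iii), we get
$$\mathcal N(H)\le\mathcal N(H^{(j)})+C_1\tau+\Delta_j,\qquad\Delta_j=\big\langle\min(1,y/\Gamma);\ |\Sigma|\le\tfrac\delta2,\ y\le\tfrac\delta2\big\rangle_U.\tag{25}$$

We bound $\Delta_j$ by using site $0$ as a probe. We have $|\tilde G_{0j}|^2=w_jy/r^2$ and $\tilde w_j\le w_j(1+y/r)$. Let $s=\max(\Gamma,y)$. On the event in (25), the density of $x$ is at least $\rho_-$ for $|x|\le s$, and there $r\le\sqrt2\,s$. Hence
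$$\Big\langle\frac{|\tilde G_{0j}|^2}{\sqrt{\tilde w_j}}\Big\rangle_{\varepsilon_0}\ge\rho_-\sqrt{w_j}\int_{-s}^{s}\frac{y\,dx}{r^2\sqrt{1+y/r}}\ge c\sqrt{w_j}\,\min(1,y/\Gamma).$$

On the other hand, $\sum_k|\tilde G_{kj}|^2=\tilde w_j/\eta$, and all sites $k\ne j$ are statistically equivalent. Let $\tilde\chi$ be the indicator of $\theta(\tilde H,z_0)\le3\tau$. It is permutation invariant and does not depend on $\zeta$. By (i), it equals $1$ whenever $\theta(H,z_0)\le2\tau$. Therefore
$$\big\langle\sqrt{w_j}\,\Delta_j;\ \theta(H,z_0)\le2\tau\big\rangle\le\frac{C}{N\eta}\big\langle\tilde\chi\sqrt{\tilde w_j(z)}\big\rangle\le\frac{C\ell\sqrt{\eta_0}}{N\eta}.\tag{26}$$
The last step uses Jensen's inequality, (13) and (20). No condition on $\theta(H,z)$ is needed for (26).

### C. Iteration

For a matrix of size $N-1+k$ with $k\le\ell^{5/4}$, let $\chi_k$ now be the indicator of
$$\theta(H,z),\ \theta(H,z_0)\le\tau+\frac{2k\sigma}{N\eta},\qquad\mathcal N(H)\le\delta+k(C_1+1)\tau .$$
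These thresholds stay below $2\tau$ and $2\delta$. By (i) and (25), $\chi_k(H^{(j)})=1$ and $\Delta_j\le\tau$ together imply $\chi_{k+1}(H)=1$.

Put $x_k=\langle\chi_kX\rangle$. By the definition of $X$, $x_k=\langle\chi_k(H^{(j)})\Psi(G_{jj})\rangle$ for $H$ of size $N+k$. Use (23) where $\Delta_j\le\tau$, and use (26) with $\Psi\le C\sqrt{w_j}$ where $\Delta_j>\tau$. This gives
$$x_k\le q^{-1}x_{k+1}+\frac{C\ell^{5/2}\sqrt{\eta_0}}{N\eta}.$$

Iterate this inequality and sum over the $O(L)$ values of $\eta$. By (24) and (ii), the probability that $\mathcal N$ enters $(\delta/2,\delta]$ for the matrix of size $N-1$ is at most
$$o(1)+\sum_\eta\frac{Cx_0}{\sqrt t}\le o(1)+\frac{CL\,q^{-\ell^{5/4}}}{\sqrt t}+C\ell^{5/2}\sqrt{t/\eta_0}\longrightarrow0.$$

Thus, with probability $1-o(1)$, $\mathcal N>\delta$ at $\eta=\eta_1$. Since $\eta_1\ll t$, this implies $M(t)\ge\delta/2$. Then $M(t/\ell)\to\infty$ by (C3), and (iv) gives $\Gamma\ge t/\ell^2$ with probability $1-o(1)$. Finally,
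$$1+\Sigma'(E)\ge\Gamma/\eta_1\ge c\,\ell^{-2}Ne^{-\ell(2A_+-A_-)}.$$
Shrinking $J$ brings both $A_\pm$ arbitrarily close to $A(E)$. With (12) and Sec. VI, this proves (4). ∎

## VIII. Conclusion and discussion

We have obtained the support of LN-RP eigenfunctions across the Anderson transition for $0<p\le1$. The leading position of the transition found in Ref. [2] is confirmed, while its localization criterion needs a logarithmic correction. The jump of $D_1$ becomes the continuous profile (5) for $p<1$ and survives at $p=1$. The tricritical states obey (10).

The drift $\ln L/L$ in (7) is larger than the width $1/L$ of the window. This may explain the exponents below $1$ fitted in Ref. [2] with a size-independent critical point. We have not, however, analysed the Kullback–Leibler measures used in those fits.

The results concern typical states and the bulk of their weight. They do not address level statistics or the transition between the two ergodic phases. Nor do they cover the transition at $p>1$, where hoppings of order one matter and (C2) fails.

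## Appendix A: Estimates for the new row

**(i)** The rank-one matrix (11) has trace norm $w_j/(\eta|G_{jj}|)\le1/\eta$. Each of the two terms of $\theta$ therefore changes by at most $\langle\hat U^2\rangle/\eta\le\sigma/(N\eta)$.

**(ii)** We use the classical weak-type bound [15]. For the Stieltjes transform $m$ of a probability measure, the set of $E$ with $\sup_{\eta>0}|m(E+i\eta)|>y$ has length at most $C/y$. Hence the energy average of $\min(1,\hat U^2\sup_\eta|G_{kk}|)$ is at most
$$C\hat U^2(1+\ln\hat U^{-2})\le C|\hat U|^{3/2}.$$
The norm $\|G\|_{HS}$ decreases in $\eta$, and at $\eta=1/N$ the Wegner bound gives $\langle\|G\|_{HS}^2\rangle\le CN^2$. Thus $\langle\sup_{\eta\ge1/N}\theta\rangle\le C\sigma=o(\tau)$.

**(iii)** Let $\mathbf U'=\mathbf U-U_je_j$. It equals its truncation except with probability $C\sigma$, so we may truncate it. Write
$$\Sigma-Y_j=2U_j(G\mathbf U')_j+\sum_{k\ne j}U_k^2G_{kk}+\sum_{\substack{k\ne l\\ k,l\ne j}}U_kU_lG_{kl}.$$
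The first term has mean square at most $4|Y_j|\sigma/(N\eta)$. For the second, the mean of $\min(1,|\cdot|)$ is at most $\theta$. The third has mean square at most $2\theta^2$. Markov's inequality gives the conditional bound. The bound on $|\Sigma|$ follows in the same way, with no index singled out.

**(iv)** The upper bound follows from Jensen's inequality over the signs and subadditivity.

The sign average of $Q^2$ is at most $3S^2$, where $S=\sum_jU_j^2w_j$. By the Paley–Zygmund inequality, $Q\ge S/2$ with sign probability at least $1/12$. Independence gives
$$\langle\min(1,S/T)\rangle_U\ge1-\langle e^{-S/T}\rangle_U\ge1-e^{-M(T)/2}.$$
This proves the lower bound.

For the last claim we may assume $M(T)\ge2$. Split the sites into $k=\lfloor M(T)/2\rfloor$ groups, each contributing at least $1$ to $M(T)$. The vectors $\sqrt\eta\sum_{j\in\text{group}}U_jGe_j$ are independent and symmetric. By the lower bound just proved, each has squared norm at least $cT$ with probability at least $c$. By Chebyshev's inequality, at least $ck/2$ of them are that long, except with probability $C/k$.

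Kleitman's theorem [16] states that, for $m$ vectors of norm at least $1$, at most $\binom{m}{\lfloor m/2\rfloor}$ of the $2^m$ signed sums lie in any open unit ball. Applied to the long vectors, it gives $P_U(Q<cT)\le Ck^{-1/2}$.

## Appendix B: Properties of the kernel

On $(0,A)$ the kernel is bounded, symmetric and nonnegative. So $\lambda(A)$ is its norm and is continuous in $A$. If $\lambda(A)>0$, there is a bounded nonnegative top eigenfunction. We also have
$$K(a+s,a'+s)\ge K(a,a')\qquad(s\ge0).\tag{B1}$$

**Strict monotonicity.** Suppose that $\lambda(A')=\lambda(A)>0$ with $A'>A$. By (B1), every shift of that eigenfunction by $s\in[0,A'-A]$ is a top eigenfunction on $(0,A')$. These shifts span an infinite-dimensional space, which contradicts compactness.

**The function $\phi$.** If $\rho_+\lambda(A_-)<1$, the Neumann series solves $\phi=1+\rho_+K\phi$ on $[0,A_-]$. The solution is continuous and at least $1$. A smooth uniform approximation satisfies $\rho_+K\phi\le(1-c)\phi$.

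**The function $\varphi$.** Choose $\rho'<\rho_-$ with $\rho'\lambda(A_+)>1$. Maximize
$$\rho'(\varphi,K\varphi)-\|\varphi\|_2^2-2c\|\varphi\|_1$$
over $0\le\varphi\le1$ on $[0,A_+]$. A maximizer exists because the constraint set is weakly compact and $K$ is compact. For small $c$ the maximum is positive, as a multiple of the top eigenfunction shows.

Downward variations give $\rho'K\varphi\ge\varphi+c$ wherever $\varphi>0$, after discarding a null set. By (B1), this persists when $\varphi$ is shifted to the right until its support reaches $A_+$. Continuity of $K\varphi$ then gives (21).

**Large $A$ in Sec. IV B.** Write $K(a,a')=k(a-a')-k(a+a')$ with $k(s)=\mu(u>|s|/2)$. Thus $K$ is convolution with $k$, acting on odd functions on $(-A,A)$. Its symbol is
$$\hat k(\xi)=\int_0^\infty\frac{2\sin2u\xi}{\xi}\,d\mu=\frac{4g}{\sqrt\pi}\Big(1-\frac83\xi^2+O(\xi^4)\Big).$$
The quantity $1-\hat k(\xi)/\hat k(0)$ lies between $c\min(\xi^2,1)$ and $\frac83\xi^2$. We claim that
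$$A^2\big[1-\lambda(A)/\hat k(0)\big]\to8\pi^2/3 .$$

The trial function $\sin(\pi a/A)$ gives the upper bound. For the lower bound, rescale the normalized maximizers to $(-1,1)$. The lower estimate on the symbol makes them precompact in $L^2$. By Fatou's lemma, a limit $f$ is an odd $H^1$ function vanishing at $\pm1$, and the lower limit is at least $\frac83\int f'^2\ge\frac83\pi^2$. Inserting the result in (3) gives (8) and (9).

## Appendix C: Conditions (C2) and (C3) for LN-RP

In all cases $\gamma\to\gamma_{AT}>2$.

For $p<1$ we have $\sigma\le N\langle|U|^q\rangle$ whenever $1<q\le3/2$. By (1), the exponent of $N$ tends to $0$ at $q=1$, where its slope is $-\gamma(1-p)/2<0$. Hence $\sigma\le N^{-c}$, which gives (C2) and the stronger hypothesis of part (b).

For $p=1$ the density of $\mu_N$ is bounded, in both Sec. IV B and Sec. IV C. Hence
$$\sigma=\ell^{-1}\int\min(e^{\ell u},e^{-\ell u/2})\,\mu_N(du)\le C\ell^{-2}.$$

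For (C3), note that $\omega(e^s)$ is the convolution of $\min(1,e^s)$ with a Gaussian, so $\ln\omega(e^s)$ is concave in $s$. We have
$$\omega(N^\gamma)\ge\tfrac12,\qquad\omega(N^2)\le\langle(N|U|)^{1/2}\rangle=N^{-\frac{p}{4(2-p)}+o(1)}.$$
By concavity, the slope of $\ln\omega(e^s)$ is at least a positive constant for all $s\le2L$. This is (C3).
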